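# On the ergodicity of certain moduli spaces of genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact connected Lie group and $\Sigma$ a sphere with $n\ge 4$ boundary circles. We prove that the pure mapping class group acts ergodically on each component of the space of irreducible representations of $\pi_1(\Sigma)$ in $G$ with boundary values in prescribed regular conjugacy classes. We also treat many singular classes. Some hypothesis is necessary: for four suitable non-central classes in $\mathrm{SU}(6)$, the moduli space has dimension two and the action is trivial. In the proof, a failure of ergodicity produces an invariant real hypersurface, whose area is a subharmonic function of the position of a puncture.

## 1. Introduction

Prescribe a conjugacy class of a compact Lie group $G$ for each boundary circle of an oriented surface. The corresponding representations of the fundamental group, up to conjugation, form a symplectic space of finite volume on which the mapping class group acts. Goldman [9] proved that the action is ergodic when the simple factors of $G$ have rank one. Pickrell and Xia [21] extended this to all compact connected groups in positive genus, with restrictions on the boundary classes in genus one. Goldman, Lawton and Xia [11] settled the one-holed torus for $\mathrm{SU}(3)$. See [4] and [10] for surveys.

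All these results in higher rank need a handle. *Is the action still ergodic on a sphere with holes?* The results we know in genus zero are Goldman's theorem and Maret's theorem [19] for the compact components of $\mathrm{PSL}(2,\mathbb R)$. We know of none in higher rank, even for $\mathrm{SU}(3)$ and four holes. We shall show that the answer is yes for all regular classes, and no in general.

Let $\Sigma$ be a sphere with $n\ge4$ boundary circles, let
$$\pi=\pi_1(\Sigma)=\langle\gamma_1,\dots,\gamma_n;\ \gamma_1\cdots\gamma_n\rangle,$$
and let $\Gamma$ be the pure mapping class group. Fix an invariant inner product $\langle\cdot,\cdot\rangle$ on the Lie algebra $\mathfrak g$, and a tuple $\mathbf C=(C_1,\dots,C_n)$ of conjugacy classes. A homomorphism $\rho\colon\pi\to G$ is *irreducible* if the Lie algebra of its centralizer is the center of $\mathfrak g$. Let $\mathcal H$ be the space of irreducible $\rho$ with $\rho(\gamma_k)\in C_k$ for all $k$. Then $\mathcal R=\mathcal H/G$ is a symplectic orbifold [13], and $\Gamma$ preserves its Liouville measure.

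A class is *regular* if the centralizers of its elements have dimension $\operatorname{rank}G$. Let $O$ be the set of $\xi\in\mathfrak g$ for which all eigenvalues of $\operatorname{ad}\xi$ have modulus less than $2\pi$. When $G$ is simply connected, the exponential map is a diffeomorphism from $O$ onto an open dense set $B$ which contains the regular elements [15, Section 3].

**Theorem.**

1. *Let $G$ be compact and connected. If every $C_k$ is regular, then $\Gamma$ acts ergodically on each connected component of $\mathcal R$.*
2. *Let $G$ be simple and simply connected, and let every $C_k$ lie in $B$. Suppose that three of the classes are regular and a fourth is non-central, or that at least $2\dim G$ of them are non-central. Then $\Gamma$ acts ergodically on $\mathcal R$.*
3. *There are four non-central classes of $\mathrm{SU}(6)$, contained in $B$, for which $\mathcal R$ is non-empty of dimension two and $\Gamma$ acts trivially.*

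*In (1) and (2) the action is weakly mixing.*

Statements (1) and (2) are proved in (3.3), and (3) in Example 3.5. We do not classify all exceptional tuples. For a given simple and simply connected group, and classes in $B$, statement (2) leaves undecided only finitely many tuples of centralizer types of the non-central classes.

In Huebschmann [15], the boundary conjugacy classes are allowed to move, their logarithms being the values of a momentum mapping. The class of an interior circle plays a similar role here. Its variation turns a Dehn twist into a torus action, and parabolic cohomology identifies that action. On the boundary, the logarithms on $B$ replace conjugacy classes by flag varieties. The criterion we obtain depends only on these flag varieties, so it is unaffected when the boundary classes move without changing type.

The proof has three steps. First, if the action is not ergodic, there is an invariant semialgebraic hypersurface. Second, each complex structure on the surface gives $\mathcal R$ a Kähler metric, and the area of the hypersurface is subharmonic as a puncture moves. The area is therefore constant, which forces the hypersurface to be tangent to certain complex directions. Third, these directions generate the whole tangent space under Lie brackets.

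Several ingredients come from elsewhere. The passage from twists to Hamiltonian flows follows Goldman and Xia [12]. The passage from a lack of invariants to Zariski dense orbits is a form of Rosenlicht's theorem, cf. [3]; Zariski density on character varieties is studied in [2] and [17]. The subharmonicity of Hodge norms goes back to Forni [7]. The pairing of twisted 1-forms into quadratic differentials is the symbol of Hitchin's connection [14], and Landesman and Litt [18] used it to exclude invariant cohomology classes. Example 3.5 was suggested by Katz's middle convolution [16] and its braid equivariance [5].

## 2. Details and proofs

In this section $G$ is simply connected, every $C_k$ lies in $B$, and $\mathcal H$ is non-empty. We regard $G$ as a group of matrices. Then $\mathcal H\subset G^n$ is a semialgebraic analytic manifold. It is connected, because the full representation space is connected [1, Theorem 7.2] and its top stratum is connected and dense [22]. The orbifold points of $\mathcal R$ form a set of codimension at least two, and we pass to orbifold charts without comment.

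The tangent space of $\mathcal R$ at $\rho$ is the parabolic cohomology group $H_\rho=\mathrm H^1_{\mathrm{par}}(\pi;\mathfrak g_\rho)$. Its symplectic form $\omega$ comes from Poincaré duality [15, (2.16)], and we use $\omega$ to identify covectors with vectors.

The preimage $\widetilde\Gamma$ of $\Gamma$ in $\operatorname{Aut}(\pi)$ acts on $\mathcal H$ by polynomial maps. An *invariant hypersurface* is a semialgebraic subset of $\mathcal H$ of codimension one which is invariant under $\widetilde\Gamma\times G$. For the facts on semialgebraic sets used below, see [6] and [25].

Write $C_k=\exp(\operatorname{Ad}(G)\xi_k)$ with $\xi_k\in O$. The non-negative eigenspaces of $\pm\sqrt{-1}\operatorname{ad}\xi_k$ span a parabolic subalgebra of $\mathfrak g_{\mathbb C}$; the sign is fixed by the orientation, see (2.7). Let $\mathcal F_k$ be the variety of its conjugates, and put
$$\mathcal F=\mathcal F_1\times\dots\times\mathcal F_n.\tag{2.1}$$
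Thus $\mathcal F_k$ consists of the Borel subalgebras when $C_k$ is regular, and is a point exactly when $C_k$ is central. The nilradical of $\mathfrak p_k\in\mathcal F_k$ is written $\mathfrak n_k$. We extend $\langle\cdot,\cdot\rangle$ bilinearly to $\mathfrak g_{\mathbb C}$.

Suppose for the moment that $G$ is simple, and choose an index $i$ for which $C_i$ is non-central. A *configuration* consists of a point $(\mathfrak p_1,\dots,\mathfrak p_n)$ of $\mathcal F$ and distinct numbers $z_k\in\mathbb C$, for $k\ne i$; we put $z_i=\infty$. To a configuration we attach a vector space and a quadratic form on it:
$$\mathcal E=\{\phi=a+zN:\ a\in\mathfrak g_{\mathbb C},\ N\in\mathfrak n_i,\ \phi(z_k)\in\mathfrak p_k\text{ for }k\ne i\},\qquad \kappa(\phi)=\langle a,N\rangle.\tag{2.2}$$
We call $\mathbf C$ *nondegenerate* if, for some such $i$, the form $\kappa$ is nondegenerate for all configurations in a non-empty Zariski open set. The case $\mathcal E=0$ is allowed. For general $G$, we require this of the projection of $\mathbf C$ to each simple factor.

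**Theorem 2.3.** *If $\mathbf C$ is nondegenerate, then $\Gamma$ acts ergodically on $\mathcal R$.*

The proof, given in (2.9), rests on two propositions which do not assume nondegeneracy.

**Proposition 2.4.** *If there is no invariant hypersurface, then $\Gamma$ acts ergodically on $\mathcal R$.*

**Proposition 2.5.** *Let $\rho$ be a smooth point of an invariant hypersurface, and let $s\in H_\rho$ be conormal to it. Give the interior of $\Sigma$ any structure of a punctured Riemann sphere, and let $\Phi$ be the $(1,0)$-part of $s$. Then the quadratic differential $\langle\Phi,\Psi\rangle$ vanishes for every $\Psi\in H^{1,0}_\rho$.*

They are proved in (2.8), after the preparations in (2.6) and (2.7).

**(2.6) Bending.** A simple closed curve $c$ cuts $\Sigma$ into two pieces, so that $\pi=\pi'*_{\langle c\rangle}\pi''$. The centralizer $Z$ of $\rho(c)$ is connected, since $G$ is simply connected. For $x\in Z$, let $x\cdot\rho$ be the homomorphism which equals $\rho$ on $\pi'$ and $x\rho x^{-1}$ on $\pi''$. The Dehn twist $T_c$ is given by $x=\rho(c)$.

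Let $\mathfrak z,\mathfrak z',\mathfrak z''$ be the Lie algebras of the centralizers of $\rho(c),\rho(\pi'),\rho(\pi'')$. The derivative of bending is the Mayer–Vietoris map $\delta\colon\mathfrak z\to H_\rho$, whose kernel is $\mathfrak z'+\mathfrak z''$. Poincaré duality gives Goldman's formula [8]
$$\omega(\delta\eta,u)=\pm\langle\eta,u|_c\rangle,\qquad \eta\in\mathfrak z,\ u\in H_\rho,\tag{2.6.1}$$
where $u|_c\in\mathrm H^1(c;\mathfrak g_\rho)\cong\mathfrak z$.

Let $F\colon G\to\mathfrak g$ be the gradient of a polynomial class function. The *bending flow* $\rho\mapsto\exp(tF(\rho(c)))\cdot\rho$ is generated by a polynomial vector field. It preserves centralizers, hence it preserves $\mathcal H$, and it is Hamiltonian on $\mathcal R$ by (2.6.1).

As $F$ varies, $F(\rho(c))$ runs through the center $\mathfrak a$ of $\mathfrak z$. So the bending flows along $c$ sweep out the set $A\cdot\rho$, where $A=\exp\mathfrak a$ is the identity component of the center of $Z$. The relation "$\rho'\in A\cdot\rho$" is semialgebraic. Indeed, for a suitable integer $m$ independent of $\rho$, the group $A$ consists of the $m$-th powers in the center of $Z$.

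**Lemma 2.6.2.** (i) *A $T_c$-invariant function in $L^2(\mathcal R)$ is invariant under the bending flows along $c$.*

(ii) *For almost every $\rho$, the homomorphism $T_c\rho$ is conjugate to an element of $A\cdot\rho$.*

*Proof.* The set where $\dim Z$ is minimal is open and has full measure. Let $U$ be a connected component of its image in $\mathcal R$. Write $\rho(c)$ as a conjugate of $\exp\xi(\rho)$, with $\xi(\rho)$ in the closed alcove. By minimality, $\xi$ maps $U$ into one open face of the alcove, and it is analytic on $U$.

Normalize $\rho$ by $\rho(c)=\exp\xi(\rho)$. Then $Z$ and $A$ are constant on $U$, and the face is parallel to $\mathfrak a$. Write $\xi=\xi_0+\xi_1$, where $\xi_1\in\mathfrak a$ and $\xi_0$ is constant and orthogonal to $\mathfrak a$. By (2.6.1), the torus $A$ acts on $U$ by bending, with momentum mapping $\pm\xi_1$.

(i) The element $\exp\xi_0$ is central in the semisimple part of $Z$, so it has finite order $m$. Hence $T_c^m$ acts on $U$ as $\exp(m\xi_1)\in A$. Decompose an invariant function into its Fourier components $f_\chi$ under $A$, regarding the weights $\chi$ as elements of $\mathfrak a$. Invariance gives
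$$\big(e^{\sqrt{-1}\,m\langle\chi,\xi_1\rangle}-1\big)f_\chi=0 .$$
If the analytic function $\langle\chi,\xi_1\rangle$ is not constant, then $f_\chi=0$ almost everywhere. If it is constant, its Hamiltonian flow $\exp(t\chi)$ acts trivially on $U$, and again $f_\chi=0$ unless $\chi=0$.

(ii) Since $\xi$ stays in one face, $u|_c\in\mathfrak a$ for every $u\in H_\rho$. By (2.6.1), the orthogonal complement of $\mathfrak a$ in $\mathfrak z$ lies in $\ker\delta$. Thus $\mathfrak z=\mathfrak z'+\mathfrak a+\mathfrak z''$.

Let $Z'$ and $Z''$ be the centralizers of $\rho(\pi')$ and $\rho(\pi'')$. The set $Z'AZ''$ is an orbit of a compact group acting on $Z$, and it is open. Hence it equals $Z$. Write $\rho(c)=z'xz''$ with $x\in A$. Then $T_c\rho$ is conjugate, by $z'$, to $x\cdot\rho$. ∎

**(2.7) Hodge norms.** Let $X=(\mathbb P^1;z_1,\dots,z_n)$ be a marked complex structure. We use three standard facts.

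*(a) Hodge decomposition* [26]. The space $H_\rho$ is the space of square integrable harmonic 1-forms with values in the flat bundle $\mathfrak g_\rho$. The $L^2$-norm $\|\cdot\|_X$ is a Kähler metric on $\mathcal R$ with Kähler form $\omega$. The summand $H^{1,0}_\rho$ of $H_\rho\otimes\mathbb C$ consists of the square integrable holomorphic forms.

*(b) Variation* ([26], [18, Section 5]). The subspace $H_\rho^{1,0}$ depends holomorphically on $X$. For $\Phi,\Psi\in H^{1,0}_\rho$, the quadratic differential $\langle\Phi,\Psi\rangle$ has at most simple poles. The derivative of $H^{1,0}_\rho$ under a motion of $z_k$ is a symmetric form on $H^{1,0}_\rho$. Its value on $(\Phi,\Psi)$ is a non-zero constant times the polar coefficient of $\langle\Phi,\Psi\rangle$ at $z_k$.

*(c) Parabolic bundles* [20], [24]. The logarithms $\xi_k$ extend the flat $G_{\mathbb C}$-bundle of $\rho$ to a holomorphic bundle $E$ on $\mathbb P^1$. At $z_k$, the values of the holomorphic sections of $\operatorname{ad}E$ that are bounded in the flat metric form a parabolic subalgebra $\mathfrak p_k$, of the type $\mathcal F_k$. This identifies $\mathcal R$ with an open part of the moduli of parabolic bundles.

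Under this identification, $H^{1,0}_\rho$ consists of the logarithmic $\operatorname{ad}E$-valued forms whose residue at $z_k$ lies in $\mathfrak n_k$. It is the holomorphic cotangent space, by Serre duality. Up to a non-zero constant, the covector $s\in H_\rho$ is the real part of its $(1,0)$-part. The stack of parabolic bundles is smooth and irreducible, and the locus where $E$ is trivial is the open substack $\mathcal F/G_{\mathbb C}$.

**Lemma 2.7.1.** *For fixed $X$, the projections $T_\rho\mathcal H\to(H_\rho,\|\cdot\|_X)$ are bounded uniformly in $\rho$, for the Euclidean metric on $\mathcal H$.*

*Proof.* A tangent vector is a cocycle $u$ with $u(\gamma_k)=w_k-\operatorname{Ad}\rho(\gamma_k)w_k$. The non-zero singular values of $1-\operatorname{Ad}g$ do not depend on $g\in C_k$. So we can take $|w_k|\le K|u|$, with $K$ independent of $\rho$.

The cocycle defines a flat affine bundle with orthogonal linear part, and $w_k$ gives a flat section near the $k$-th puncture. Glue these sections and the local flat sections of a fixed finite cover by a fixed partition of unity. The derivative of the resulting section is a closed form representing $\pm u$. It is supported in a fixed compact set, and it is bounded by a uniform constant times $|u|$. The harmonic representative has no larger norm. ∎

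Now move one puncture and keep the others fixed. The parameter space $Y$ is a sphere with $n-1\ge3$ punctures. Its universal cover is the unit disc, which parametrizes marked complex structures $X_t$, and the deck transformations act through $\Gamma$.

**Lemma 2.7.2.** *Let $0\ne s\in H_\rho$. The function $t\mapsto\log\|s\|_{X_t}$ is subharmonic, and it is Lipschitz for the hyperbolic metric with a universal constant. If $\|s\|_{X_t}$ is harmonic, then, for every $t$, the quadratic differentials $\langle s^{1,0},\Psi\rangle$ have no pole at the moving puncture.*

*Proof.* It suffices to work at $t=0$. Choose an orthonormal basis of $H^{1,0}_\rho$ there, and write $s=(\Phi,\overline\Phi)$, normalizing the norm so that $\|s\|_{X_0}=|\Phi|$. At time $t$, the space $H^{1,0}_\rho$ is the graph of a symmetric matrix $\Omega(t)$. This matrix is holomorphic in $t$, has norm less than one, and vanishes at $0$.

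The $(1,0)$-part of $s$ at time $t$ is $(x,\Omega x)$, where $\Phi=x+\overline\Omega\,\overline x$. Therefore
$$\|s\|_{X_t}^2=|x|^2-|\Omega x|^2=|\Phi|^2-2\operatorname{Re}(\Phi^T\Omega\Phi)+2|\Omega\Phi|^2+O(|t|^3).$$
Put $\Omega'=\Omega'(0)$. The Schwarz lemma gives $\|\Omega'\|\le1$, which proves the Lipschitz bound. Moreover, at $t=0$,
$$\partial_t\partial_{\bar t}\log\|s\|^2_{X_t}=\frac{2|\Omega'\Phi|^2}{|\Phi|^2}-\frac{|\Phi^T\Omega'\Phi|^2}{|\Phi|^4}\ \ge\ \frac{|\Omega'\Phi|^2}{|\Phi|^2}.$$
This proves subharmonicity. If $\|s\|_{X_t}$ is harmonic, its logarithm is superharmonic, so $\Omega'\Phi=0$. The last assertion now follows from (b). ∎

**(2.8) Proofs of Propositions 2.4 and 2.5.**

*Proof of 2.4.* We first show that almost every orbit of $\widetilde\Gamma\times G$ is Zariski dense in $\mathcal H$.

Let $I_e(\rho)$ be the space of real polynomials of degree at most $e$ which vanish on the orbit of $\rho$. The condition $P\in I_e(\rho)$ is a system of polynomial equations in $(\rho,P)$, and finitely many of them suffice. Hence the orthogonal projector onto $I_e(\rho)$ is an invariant semialgebraic function of $\rho$.

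Suppose that this function is not constant almost everywhere. A sublevel set of one of its entries is then an invariant semialgebraic set such that both it and its complement have interior points. A semialgebraic set of codimension two cannot disconnect $\mathcal H$. So the topological boundary of the sublevel set is an invariant hypersurface, contrary to the hypothesis.

Thus $I_e(\rho)$ is constant almost everywhere. Its elements vanish almost everywhere on $\mathcal H$, hence everywhere. Letting $e$ vary proves the claim.

Let $\mathfrak L$ be the Lie algebra generated by the infinitesimal conjugations and by the bending vector fields of all the splittings in (2.6). The orbit $L$ of a point $\rho$ under these flows is an immersed manifold, with tangent space $\mathfrak L(\rho)$ at $\rho$ [23]. The group $\widetilde\Gamma$ is countable and is generated by twists and inner automorphisms. By Lemma 2.6.2(ii), we can therefore choose $\rho$ so that its $(\widetilde\Gamma\times G)$-orbit is Zariski dense and lies in $L$.

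For a finite sequence $w$ of the generating flows, apply them successively to $\rho$, with arbitrary times. Let $V_w$ be the Zariski closure of the set so obtained. It is irreducible, because that set is an analytic image of a Euclidean space. By (2.6), the set lies in a semialgebraic subset of $L$, so $\dim V_w\le\dim L$.

Any two of the $V_w$ lie in a third, obtained by concatenation. Hence one of maximal dimension contains all the others. It contains $L$, and therefore $\mathcal H$. Consequently $\dim L=\dim\mathcal H$.

The set $S$ where $\mathfrak L$ fails to span the tangent space is thus a proper subset of $\mathcal H$. It is invariant and is defined by polynomial equations. By the hypothesis it has codimension at least two, so $\mathcal H\setminus S$ is connected.

By Lemma 2.6.2(i), a bounded invariant function is annihilated, as a distribution, by the generators of $\mathfrak L$. It is then annihilated by all of $\mathfrak L$, and so it is constant almost everywhere on $\mathcal H\setminus S$. ∎

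*Proof of 2.5.* Let $\mathcal W\subset\mathcal R$ be the image of the set of points where the invariant hypersurface is a smooth manifold of codimension one. Write $d=\dim\mathcal R$. Let $\operatorname{Area}(X)>0$ be the $(d-1)$-dimensional volume of $\mathcal W$ for the metric $\|\cdot\|_X$.

This number is finite. Indeed, the invariant hypersurface contains a semialgebraic set which meets each of its $G$-orbits exactly once. That set is bounded and has dimension $d-1$, so its Euclidean volume is finite. Lemma 2.7.1 then bounds $\operatorname{Area}(X)$.

Along $\mathcal W$, write the Liouville density as the product of a conormal covector $s$ and a density $\nu$ on $\mathcal W$. All the metrics $\|\cdot\|_X$ have the Liouville density as their volume element. Hence
$$\operatorname{Area}(X)=\int_{\mathcal W}\|s\|_X\,d\nu,\tag{2.8.1}$$
where $s$ and $\nu$ do not depend on $X$.

Move one puncture. Since $\mathcal W$ is $\Gamma$-invariant, $\operatorname{Area}(X_t)$ descends to $Y$. An integral of functions with subharmonic logarithm again has subharmonic logarithm. By Lemma 2.7.2, $\log\operatorname{Area}$ is therefore subharmonic on $Y$, and it is Lipschitz for the hyperbolic metric.

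At a puncture of $Y$ with local coordinate $q$, it grows at most like $\log\log(1/|q|)$. Since this is $o(\log(1/|q|))$, the function extends subharmonically to the sphere. It is therefore constant.

Each integrand $\|s\|_{X_t}$ in (2.8.1) satisfies the mean value inequality, and the integral satisfies it with equality. Thus the integrands satisfy it with equality for almost every point of $\mathcal W$, and by continuity for every point. So they are harmonic.

By Lemma 2.7.2, $\langle\Phi,\Psi\rangle$ has no pole at the moving puncture. The puncture and the initial complex structure were arbitrary. Hence $\langle\Phi,\Psi\rangle$ is a holomorphic quadratic differential on $\mathbb P^1$, and it vanishes. ∎

**(2.9) The proof of Theorem 2.3.** By Proposition 2.4, it suffices to show that there is no invariant hypersurface. Suppose that there is one.

Choose the punctures generically. Then there is a non-empty invariant Zariski open subset of $\mathcal F$ on which the form (2.2) is nondegenerate for every simple factor. Each factor is treated in a coordinate on $\mathbb P^1$ which sends its chosen puncture to infinity.

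A real hypersurface is not contained in a proper complex analytic subset. By (2.7)(c), we therefore obtain a piece $\widehat{\mathcal W}$ of smooth real hypersurface in this open subset of $\mathcal F$. It is tangent to the $G_{\mathbb C}$-orbits, and its conormals satisfy Proposition 2.5.

The forms $\Psi$ split according to the simple factors. We fix one factor and show that $\widehat{\mathcal W}$ is tangent to all directions in $\mathcal F$ belonging to it. Doing so for each factor gives a contradiction. From now on the notation refers to this factor, and we number the punctures so that $i=n$.

A holomorphic covector which annihilates the $G_{\mathbb C}$-orbit is a tuple $(N_1,\dots,N_n)$ with $N_k\in\mathfrak n_k$ and $\sum N_k=0$. It corresponds to the form
$$\Psi=\sum_{k<n}\frac{N_k\,dz}{z-z_k}=\Big(-\frac{N_n}{z}+\frac{M}{z^2}+\cdots\Big)dz,\qquad M=\sum_{k<n}z_kN_k .$$
Let $V=\mathfrak n_n\oplus\mathfrak g_{\mathbb C}/\mathfrak p_n$, with the nondegenerate symmetric form
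$$b\big((N,a),(N',a')\big)=\langle N,a'\rangle+\langle N',a\rangle .$$
Put $\ell(\Psi)=(-N_n,M)\in V$. The coefficient of $z^{-3}dz^2$ in $\langle\Phi,\Psi\rangle$ is $b(\ell\Phi,\ell\Psi)$. By Proposition 2.5, the conormal $\Phi$ of $\widehat{\mathcal W}$ satisfies
$$\ell\Phi\in\operatorname{im}\ell\cap(\operatorname{im}\ell)^\perp.\tag{2.9.1}$$

Let $v(N,a)$ be the tangent vector $(z_1N,\dots,z_{n-1}N,-a)$ of $\mathcal F$, taken modulo the orbit directions. Then
$$\Psi(v(N,a))=\langle M,N\rangle-\langle N_n,a\rangle=b\big(\ell\Psi,(N,a)\big).$$
Thus $(\operatorname{im}\ell)^\perp=\ker v$.

The vector $v(N,a)$ vanishes exactly when $a$ has a representative in $\mathfrak g_{\mathbb C}$ with $a+z_kN\in\mathfrak p_k$ for all $k<n$. So $\ker v$ is the image of $\mathcal E$ in $V$, and $b$ pulls back to the quadratic form $2\kappa$. Since $\kappa$ is nondegenerate, the intersection in (2.9.1) is zero.

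It follows that $\ell\Phi=0$. In other words, $\widehat{\mathcal W}$ is tangent to $v(V)$.

For $u\in\mathfrak g_{\mathbb C}$ and $m\ge0$, consider the vector field
$$u^{[m]}=(z_1^mu,\dots,z_{n-1}^mu,0)$$
on $\mathcal F$. Taking $N=0$ shows that $\widehat{\mathcal W}$ is tangent to the factor $\mathcal F_n$. Locally it is therefore a product with an open subset of $\mathcal F_n$. Being tangent to the orbits, it is then tangent to every $u^{[0]}$.

Taking $a=0$ shows that it is tangent to $N^{[1]}$ for $N\in\mathfrak n_n$. Because of the product structure, we may vary $\mathfrak p_n$ in an open set. The corresponding nilradicals span a non-zero ideal, which is all of $\mathfrak g_{\mathbb C}$. Hence $\widehat{\mathcal W}$ is tangent to every $u^{[1]}$.

Vector fields tangent to a hypersurface are closed under brackets, and $[u^{[m]},w^{[1]}]=\pm[u,w]^{[m+1]}$. Since $\mathfrak g_{\mathbb C}$ is perfect, all the $u^{[m]}$ are tangent to $\widehat{\mathcal W}$. The $z_k$ are distinct, so by Vandermonde's determinant these fields span the tangent space of $\mathcal F_1\times\dots\times\mathcal F_{n-1}$. This is the required tangency. ∎

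**Remark 2.10.** The hypothesis $C_k\subset B$ is used in (2.7)(c). For a class outside $B$, the bounded sections define a parahoric structure which need not come from a flag. The space (2.2) would then have to be replaced, and we do not pursue this.

## 3. The case of regular classes, and other cases

We now verify nondegeneracy. In Lemmas 3.1 and 3.2, $G$ is simple and simply connected and the classes lie in $B$. The dimension of $\mathcal E$ is minimal on a Zariski open set of configurations, and on that set degeneracy of $\kappa$ is a closed condition. So it suffices to prove that $\kappa$ is nondegenerate on a Zariski dense set.

**Lemma 3.1.** *If $C_1,C_2,C_3$ are regular and $C_n$ is non-central, then $\mathbf C$ is nondegenerate.*

*Proof.* Take $i=n$. Let $\mathfrak k\oplus\mathfrak s$ be a Cartan decomposition of the split real form of $\mathfrak g_{\mathbb C}$. We may take $\langle\cdot,\cdot\rangle$ to be the Killing form, which is positive definite on $\mathfrak s$.

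Let $\mathfrak h\subset\mathfrak s$ be a maximal abelian subspace. Choose a regular element of $\mathfrak s$ with non-zero component in every simple root space of $\mathfrak h$, and let $\mathfrak h'$ be its centralizer in $\mathfrak s$. Every simple root vanishes on $\mathfrak h\cap\mathfrak h'$, so $\mathfrak h\cap\mathfrak h'=0$.

Choose opposite real Borel subalgebras $\mathfrak b_1,\mathfrak b_3$ containing $\mathfrak h$, and opposite real Borel subalgebras $\mathfrak b_2,\mathfrak b_n$ containing $\mathfrak h'$. For real $z_1,z_2,z_3$, consider the real vector space
$$\mathcal E'=\{a+zN:\ N\in[\mathfrak b_n,\mathfrak b_n],\ \ a+z_kN\in\mathfrak b_k\ \text{ for }k=1,2,3\}.$$
A count of equations gives $\dim\mathcal E'\ge\operatorname{rank}G$, with equality exactly when the equations are independent.

First take $z_1=z_3=0$ and $z_2=1$. Then $a\in\mathfrak b_1\cap\mathfrak b_3=\mathfrak h$. Write $a=a_-+a_0+a_+$ in the decomposition
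$$[\mathfrak b_2,\mathfrak b_2]\oplus\mathfrak h'\oplus[\mathfrak b_n,\mathfrak b_n].$$
The remaining condition says that $N=-a_+$. Thus $\mathcal E'\cong\mathfrak h$, and the equations are independent. Moreover,
$$\kappa=-\langle a_-,a_+\rangle=-\tfrac12\langle a-a_0,a-a_0\rangle .$$
Here $a-a_0$ lies in $\mathfrak s$, and it is non-zero unless $a=0$. So $\kappa$ is negative definite on $\mathcal E'$.

Because the equations are independent, $\mathcal E'$ varies continuously under small real perturbations of $z_1,z_2,z_3$ and of the four Borel subalgebras. Hence $\kappa$ remains negative definite under such perturbations.

Take a perturbation with $z_1\ne z_3$. Let $\mathfrak p_n\in\mathcal F_n$ contain $\mathfrak b_n$, so that $\mathfrak n_n\subset[\mathfrak b_n,\mathfrak b_n]_{\mathbb C}$. For $3<k<n$, choose any real $\mathfrak p_k$ and real $z_k$, with all the points distinct. Then $\mathcal E$ is the complexification of a subspace of $\mathcal E'$, so $\kappa$ is nondegenerate on it. These configurations form an open subset of the real configurations, and are therefore Zariski dense. ∎

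**Lemma 3.2.** *If at least $2\dim G$ of the classes are non-central, then $\mathbf C$ is nondegenerate.*

*Proof.* Choose $i$ with $C_i$ non-central. The polynomials $a+zN$ with $N\in\mathfrak n_i$ form a space of dimension less than $2\dim G$. We impose the conditions at the other non-central punctures one at a time.

If a non-zero $\phi$ remains, choose a new point $z_k$ with $\phi(z_k)\ne0$. Then choose $\mathfrak p_k$ not containing $\phi(z_k)$. This is possible because the conjugates of a proper parabolic subalgebra intersect in a proper ideal, which is zero. The dimension drops at each step. So $\mathcal E=0$ for some configuration, and hence on a Zariski open set. ∎

**(3.3) The proof of statements (1) and (2).** Ergodicity in (2) follows from Theorem 2.3 and the two lemmas. For simply connected $G$, ergodicity in (1) follows by applying Lemma 3.1 to each simple factor. If $\mathbf C$ is nondegenerate, so is the tuple $(C_k\times C_k)$ in $G\times G$. Its moduli space is $\mathcal R\times\mathcal R$, and this gives weak mixing.

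Now let $G$ be any compact connected group. It is finitely covered by the product of a torus and a simply connected group. Since $\pi$ is free, every representation lifts to this covering group, and regular classes lift to regular classes. The torus contributes only a point to the moduli space, because $\Sigma$ has genus zero.

Each component of $\mathcal H$ is therefore finitely and equivariantly covered by the corresponding connected space for a tuple of regular classes in a simply connected group. Ergodicity and weak mixing pass to the quotient. ∎

**Remark 3.4.** (i) Statement (1) also covers reducible representations with regular boundary classes. The identity component of the centralizer of such a representation is a torus. The representation is irreducible in the centralizer of that torus, which is a compact connected group, and its boundary classes are regular there.

(ii) Every class of $\mathrm{SU}(N)$ is a central multiple of a class in $B$, and the central factors can be absorbed into a regular class. So for $\mathrm{SU}(N)$ the first alternative of (2) holds without the restriction to $B$.

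(iii) The fourth non-central class in (2) is needed when $\operatorname{rank}G\ge2$. If three classes are regular and the others central, then $\Gamma$ acts trivially. When $\mathcal R$ is non-empty, its dimension is $\dim G-3\operatorname{rank}G>0$.

**Example 3.5.** We prove statement (3). It is convenient to work in $\mathrm U(6)$. Our classes will be close to the identity, and multiplication by scalars close to one moves them into $B\subset\mathrm{SU}(6)$ without changing the action.

Suppose that each of $C_1,C_2,C_3$ has the eigenvalue $1$ with multiplicity four, and two further distinct eigenvalues. Suppose that $C_4^{-1}$ has two distinct eigenvalues $\lambda,\mu\ne1$, each with multiplicity three. Each of the four classes has dimension $18$. So $\mathcal R$, if non-empty, has dimension $72-2\cdot35=2$.

*The action is trivial.* Write $g_k=\rho(\gamma_k)$ and $P=g_1g_2g_3$. Write $g_3^{-1}=1+u\beta u^*$, where $u\colon\mathbb C^2\to\mathbb C^6$ is an isometry and $\beta$ is an invertible diagonal matrix determined by $C_3$. Let $\Pi$ be the projection onto the $\lambda$-eigenspace of $P$, and put $m=u^*\Pi u$. For $x\ne\lambda,\mu$, define the $2\times2$ matrix
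$$R(x)=1+\beta u^*(P-x)^{-1}Pu=1+\beta\Big(\frac{\lambda}{\lambda-x}\,m+\frac{\mu}{\mu-x}\,(1-m)\Big).$$
Since $g_1g_2=Pg_3^{-1}$, we have
$$\det(g_1g_2-x)=\det(P-x)\det R(x),\qquad\dim\ker(g_1g_2-x)=\dim\ker R(x).$$

The fixed spaces of $g_1$ and $g_2$ meet in dimension at least two. Hence $R(1)=0$. This equation determines $m$ from $\beta,\lambda,\mu$, because $\lambda/(\lambda-1)\ne\mu/(\mu-1)$. The characteristic polynomial of $g_1g_2$ is therefore constant on $\mathcal R$. The same argument applies to $g_2g_3$, which is conjugate to $Pg_1^{-1}$.

The bending flows along $\gamma_1\gamma_2$ and $\gamma_2\gamma_3$ thus have constant Hamiltonians, so they act trivially on $\mathcal R$. By Lemma 2.6.2(ii) and continuity, so do the two Dehn twists. These twists generate $\Gamma$ modulo the boundary twists, which always act trivially.

*The space $\mathcal R$ is non-empty for suitable classes.* Take an irreducible triple of Hermitian $3\times3$ matrices with simple spectra and sum zero. Subtract from each its least eigenvalue, and rescale. This gives an irreducible triple $Y_1,Y_2,Y_3$ of positive semidefinite matrices of rank two, with simple spectra and sum $1$.

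Write $Y_k=u_ku_k^*$, where $u_k\colon\mathbb C^2\to\mathbb C^3$ is injective, and let $U=(u_1,u_2,u_3)\colon\mathbb C^6\to\mathbb C^3$. Then $Q=U^*U$ is a projection of rank three. Let $e_k$ be the projection of $\mathbb C^6$ onto its $k$-th summand $\mathbb C^2$, and put
$$X_k=(1+Q)^{1/2}e_k(1+Q)^{1/2}\quad(k=1,2,3),\qquad X_4=-(1+Q).$$
These four matrices have sum zero. For $k\le3$, the matrix $X_k$ has rank two. Its non-zero eigenvalues are those of $1+u_k^*u_k$, and they are distinct. The eigenvalues of $X_4$ are $-1$ and $-2$, each with multiplicity three.

The quadruple is irreducible. Indeed, a matrix $T$ commuting with it commutes with $Q$ and with the $e_k$. Then $UTU^*$ commutes with the $Y_k$, so it is a scalar $\tau$. Thus $T-\tau$ vanishes on $\operatorname{im}U^*$. It then vanishes on each $e_k(\operatorname{im}U^*)=\mathbb C^2$, and so $T=\tau$.

Finally we let the conjugacy classes move. On the product of the unitary orbits of $X_1,\dots,X_4$, consider the map
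$$(X'_1,\dots,X'_4)\longmapsto\frac1{\sqrt{-1}\,\varepsilon}\log\big(e^{\sqrt{-1}\,\varepsilon X'_1}\cdots e^{\sqrt{-1}\,\varepsilon X'_4}\big).$$
It takes values in the traceless Hermitian matrices, and it extends smoothly to $\varepsilon=0$ as the sum. By irreducibility, the sum is a submersion at $(X_1,\dots,X_4)$. Hence for small $\varepsilon>0$ the map has a zero near that point, and this zero is still irreducible. Its exponentials define a point of $\mathcal H$ for classes of the required kind. This completes the proof of the Theorem. ∎
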